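\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsfonts,amssymb,amscd,amsthm}

\DeclareMathOperator{\Ell}{Ell}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ev}{ev}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{\bf On the homotopy classification of elliptic operators on metric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

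\begin{document}
\maketitle

\begin{abstract}
We classify elliptic singular integral operators up to stable homotopy on an arbitrary compact connected metric space with a doubling measure. Two operators are stably homotopic exactly when they have the same $K$-homology class, and a class comes from an operator exactly when its Chern character satisfies a scale-invariant bound. As a corollary, elliptic operators give the whole $K$-homology group on Lipschitz manifolds and on subanalytic sets, including projective varieties, with their induced metrics. On some Jordan curves they do not.
\end{abstract}

\tableofcontents

\section{Introduction}

The analytic approach to $K$-homology goes back to Atiyah~\cite{At}, who associated a class in $K_0(X)$ with every Fredholm operator that almost commutes with the continuous functions on a compact space $X$. By the work of Kasparov~\cite{Ka} and Brown, Douglas and Fillmore~\cite{BDF}, these abstract operators, taken up to stable homotopy, form the group $K_0(X)$. On a closed smooth manifold the same group comes from a much smaller supply of operators, the elliptic pseudodifferential ones. Singer~\cite{Si} proposed to extend elliptic theory to nonsmooth spaces, and one wants to know on which of them concrete operators still give exactly $K$-homology.

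Nazaikinskii, Savin and Sternin~\cite{NSS} proved that they do on stratified manifolds with iterated edge metrics. For related results on edges, corners, fibred corners and Lie manifolds, see \cite{Sa,NSS2,DL,DLR,BL}. All these theories start from a smooth blow-up and a metric of prescribed form. A Lipschitz manifold comes with no such structure, and the metric induced on an algebraic variety is in general not of iterated cone type~\cite{GL}. On oriented Lipschitz manifolds one has the twisted signature operators of Teleman and Hilsum \cite{Te,Hi} (see also \cite{CST}), but they account for $K$-homology only after inverting~$2$.

One class of zero-order operators needs only a metric and a doubling measure: the singular integrals of Calder\'on and Zygmund~\cite{CW}. We solve the classification problem for this class. On every compact connected (more generally, uniformly perfect) metric space $X$ with a doubling measure, our main theorem gives an isomorphism
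\begin{equation}\label{main}
\Ell_*(X)\simeq K_*^b(X)\subset K_*(X).
\end{equation}
Here $\Ell_*(X)$ is the group of stable homotopy classes of elliptic singular integral operators. The subgroup $K^b_*(X)$ is described after embedding $X$ in $\RR^N$. It consists of the classes whose Chern character is Alexander dual to closed forms $\beta$ on $\RR^N\setminus X$ with $|\beta(x)|\le C\dist(x,X)^{-\deg\beta}$. Thus the $K$-homology class is always a complete invariant, and the only obstruction to the existence of an operator in a given class is a growth condition in real homology.

In Sec.~\ref{appl} we show that the obstruction vanishes on subanalytic sets, whatever cusps they have, on Lipschitz manifolds, and on the stratified manifolds of~\cite{NSS}. On all these spaces $\Ell_*(X)\simeq K_*(X)$ integrally. By Sullivan's theorem~\cite{Su}, this covers every closed topological manifold of dimension other than four. We also give a Jordan curve on which the obstruction is nonzero. Our operators are defined by kernel estimates, and our homotopies by uniform estimates rather than norm continuity. So \eqref{main} answers the question of~\cite{NSS} on far more general spaces, but it does not formally contain the classification for the particular calculus used there.

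The proof combines harmonic analysis, noncommutative geometry and quantitative topology. Following Meyer~\cite{MC}, we write operators as almost diagonal matrices, using the wavelets of Auscher and Hyt\"onen~\cite{AH}. The resulting algebra is Morita equivalent to a crossed product by the group of translations and dilations; compare the description of pseudodifferential operators in~\cite{DS}. Connes' Thom isomorphism~\cite{Co} then turns an elliptic operator into a Lipschitz map from hyperbolic space to a unitary group or a Grassmannian. This step is akin to Poincar\'e duality in uniform $K$-homology \cite{Sp,En}. By a theorem of Higson and Roe~\cite{HR1}, passing to $K$-homology amounts to forgetting the Lipschitz bound. It remains to compare Lipschitz and continuous homotopy theory. For this we adapt the rounding of cochains used in \cite{FW,CDMW,Ma}.

\section{Metric spaces and singular integral operators}

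\subsection{Admissible spaces}

\begin{definition}
An \emph{admissible space} is a compact metric space $X$ with more than one point, together with a finite Borel measure $\mu$, such that for some $C,c>0$
\[
0<\mu(B(x,2r))\le C\mu(B(x,r)),\qquad B(x,r)\setminus B(x,cr)\ne\varnothing
\]
whenever $x\in X$ and $0<r<\diam X$.
\end{definition}

The first condition is the doubling property. The second, uniform perfectness, is automatic if $X$ is connected. Together they imply reverse doubling: $\mu(B(x,sr))\le Cs^\kappa\mu(B(x,r))$ for some $\kappa>0$ and all $s\le1$, $r<\diam X$. Every compact subset of $\RR^N$ carries a doubling measure~\cite{VK}.

By Assouad's theorem~\cite{As}, there is an embedding $\iota:X\to\RR^N$ such that $|\iota x-\iota y|$ is comparable to $d(x,y)^\theta$ for some $\theta\in(0,1]$. Fix any such embedding with connected complement; connectedness can be arranged by adding a coordinate. The class of operators defined below does not change if $d(x,y)$ is replaced by $|\iota x-\iota y|$. We therefore regard $X$ as a subset of $\RR^N$ with the Euclidean distance.

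\subsection{Operators and their matrices}

Put $V(x,y)=\mu(B(x,|x-y|))$.

\begin{definition}\label{sio}
A bounded operator $T$ on $L^2(X,\mu)$ is a \emph{singular integral operator} (SIO) if the following conditions hold for some $\e>0$.
\begin{enumerate}
\item One has $Tu(x)=\int K(x,y)u(y)\,d\mu(y)$ for almost all $x\notin\supp u$, where $|K(x,y)|\le C/V(x,y)$ and, for $2|x-x'|\le|x-y|$,
\[
|K(x,y)-K(x',y)|+|K(y,x)-K(y,x')|\le\frac{C}{V(x,y)}\Bigl(\frac{|x-x'|}{|x-y|}\Bigr)^{\e}.
\]
\item The functions $T1$ and $T^*1$ are H\"older continuous with exponent $\e$.
\end{enumerate}
A family $T_s$, $s\in[0,1]$, of SIO is \emph{regular} if it is weakly continuous and if $\e$, $C$, and the bounds for the H\"older norms and for $\|T_s\|$ can be chosen independently of $s$.
\end{definition}

These notions apply entrywise to operators on $L^2(X,\CC^k)$. Multiplications by H\"older functions are SIO. So are the pseudodifferential operators of class $S^0_{1,0}$ on a closed Riemannian manifold.

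\paragraph{Wavelets.}
We use the following result of \cite[Theorem~7.1]{AH}. There are $\delta\in(0,1)$, $\eta>0$, nested $\delta^j$-separated and $2\delta^j$-dense sets $X_j\subset X_{j+1}\subset X$, and an orthonormal basis $\{\psi_\la\}$ of the orthogonal complement of the constants, indexed by the pairs $\la=(y_\la,t_\la)$ with $t_\la=\delta^j$ and $y_\la\in X_{j+1}\setminus X_j$, such that
\begin{equation}\label{wave}
|\psi_\la(x)|+\Bigl(\frac{t_\la}{|x-x'|}\Bigr)^{\eta}|\psi_\la(x)-\psi_\la(x')|\le C\mu_\la^{-1/2}e^{-c|x-y_\la|/t_\la}
\end{equation}
for $0<|x-x'|\le t_\la$. Here $\mu_\la=\mu(B(y_\la,t_\la))$. We call $j$ the \emph{level} of $\la$. We add the normalized constant to the basis and label it by one more point of $X\times\RR_+$.

The index set $\Lambda$ lies in the half-space $H=\RR^N\times\RR_+$, which we equip with the hyperbolic metric $t^{-2}(dx^2+dt^2)$. It is uniformly discrete. By uniform perfectness, every ball of radius $\delta^j$ in $X$ contains a point $y_\la$ of level $j+O(1)$. Hence $\Lambda$ is at finite Hausdorff distance from the set
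\[
\cC=X\times(0,1]\subset H.
\]

\paragraph{Band matrices.}
Let $D$ be one of the algebras $\CC$, $I=C[0,1]$, and $\cK$ (the compact operators). A \emph{band matrix} over $D$ is a matrix $(a_{\la\nu})_{\la,\nu\in\Lambda}$ with uniformly bounded entries in $D$ that vanish when the hyperbolic distance between $\la$ and $\nu$ is large. Denote by $A(D)$ the closure of the band matrices in the operator norm on $\ell^2(\Lambda)\otimes D$, and put
\[
Q(D)=A(D)\big/\bigl(\cK(\ell^2\Lambda)\otimes D\bigr).
\]
We identify $\ell^2(\Lambda)$ with $L^2(X,\mu)$. For $f\in C(X)$, let $f_\Lambda$ be the diagonal matrix with entries $f(y_\la)$. It commutes with $A(D)$ modulo $\cK(\ell^2\Lambda)\otimes D$.

\begin{proposition}\label{matrices}
\textup{(1)} Every band matrix over $I$ is a regular family of SIO.

\textup{(2)} Every regular family of SIO belongs to $A(I)$.

\textup{(3)} For $f\in C(X)$, the operator $f-f_\Lambda$ is compact.
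\end{proposition}

\begin{proof}
(1) Consider a kernel $\sum_\la a_\la g_\la(x)g'_\la(y)$, where the $a_\la$ are bounded and $g_\la,g_\la'$ satisfy \eqref{wave}. Its part of level $j$ is at most
\[
C\mu(B(x,\delta^j))^{-1}e^{-c|x-y|/\delta^j}.
\]
The differences in Definition~\ref{sio} obey the same bound with the additional factor $(|x-x'|/\delta^j)^\eta$. Sum over $j$, using reverse doubling for $\delta^j\ge|x-y|$ and doubling for the other levels. This gives the kernel estimates. A band matrix is a finite sum of such kernels, and $T1$, $T^*1$ are finite combinations of basis functions. Weak continuity follows from the continuity of the entries.

(2) Choose Lipschitz bumps $\phi_\la$ of integral one, adapted to the balls $B(y_\la,t_\la)$. For a H\"older function $b$, form the paraproduct
\[
\Pi_bu=\sum_\la\langle b,\psi_\la\rangle\langle u,\phi_\la\rangle\psi_\la,
\]
the sum being over the nonconstant $\psi_\la$. We have $|\langle b,\psi_\la\rangle|\le Ct_\la^\e\mu_\la^{1/2}$. So $\Pi_b$ satisfies the kernel estimates by the argument in (1), and its part of level $j$ has finite rank and norm $O(\delta^{j\e})$. Moreover, $b-\Pi_b1$ is constant and $\Pi_b^*1=0$. Subtract from $T_s$ the norm-continuous compact family $\Pi_{T_s1}+\Pi^*_{T_s^*1}$ and a continuous scalar function of $s$. This reduces us to the case $T_s1=T_s^*1=0$.

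For such operators, the wavelet proof of the $T(1)$ theorem (\cite[Sec.~12]{AH}; see \cite{MC} for $\RR^n$) gives the almost diagonal estimate
\[
|\langle T_s\psi_\la,\psi_\nu\rangle|\le C\,\frac{(\mu_\la\mu_\nu)^{1/2}}{\mu(B(y_\la,r))}\Bigl(\frac{\min(t_\la,t_\nu)}{r}\Bigr)^{2\e'},
\qquad r=t_\la+t_\nu+|y_\la-y_\nu|,
\]
with $\e'>0$ and $C$ independent of $s$. Splitting each level into dyadic annuli, we find that
\[
\sup_\la\sum_\nu\frac{\mu_\nu}{\mu(B(y_\la,r))}\Bigl(\frac{\min(t_\la,t_\nu)}{r}\Bigr)^{\e'}<\infty .
\]
The hyperbolic distance from $\la$ to $\nu$ is at most $2\log(r/\min(t_\la,t_\nu))+C$. By the Schur test with weights $\mu_\la^{1/2}$, the entries at distance greater than $\rho$ form a matrix of norm $O(e^{-\e'\rho/2})$, uniformly in $s$.

(3) We may assume that $f$ is Lipschitz. By \eqref{wave} and the Cauchy--Schwarz inequality, the map $\psi_\la\mapsto(f-f(y_\la))\psi_\la$ has norm $O(\delta^j)$ on the span of level $j$. This span is finite-dimensional.
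\end{proof}

In particular, the norm closure of the set of SIO is $A(\CC)$, the uniform Roe algebra of $\Lambda$.

\section{$\Ell$-groups}

\begin{definition}
An SIO $T$ on $L^2(X,\CC^k)$ is \emph{elliptic} if it is Fredholm, that is, if
\begin{equation}\label{apriori}
\|u\|\le C\|Tu\|+\|Su\|,\qquad \|u\|\le C\|T^*u\|+\|Su\|
\end{equation}
for some compact operator $S$. A \emph{homotopy} is a regular family satisfying \eqref{apriori} with $C$ and $S$ independent of $s$. Elliptic operators $T$ and $T'$ are \emph{stably homotopic} if $T\oplus1$ and $T'\oplus1$ are homotopic for identity matrices of suitable sizes.
\end{definition}

These are the homotopies customarily used for nonhomogeneous symbols; see \cite[Theorem~19.2.3]{Ho} and the supplement to~\cite{NSS}.

\medskip
\textbf{Even groups.} We write $\Ell_0(X)$ for the set of stable homotopy classes of elliptic SIO.

\textbf{Odd groups.} The set $\Ell_1(X)$ is defined in the same way from self-adjoint operators and self-adjoint homotopies, with stabilization by both $1$ and $-1$.

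\medskip
Both are abelian groups under direct sum, as Lemma~\ref{ellk} will show. Our task is to compute them.

\begin{remark}
Ellipticity is a condition on the small-scale behavior of $T$. A uniformly discrete subset of $H$ has property~A. So by~\cite{SW}, $T$ is elliptic if and only if all limit operators of its matrix along sequences with $t_\la\to0$ are invertible. These limit operators take the place of the operator-valued symbols on the strata in~\cite{NSS}. We shall not need this fact.
\end{remark}

\section{Main theorem}

\paragraph{The map into $K$-homology.}
By Proposition~\ref{matrices}, an elliptic SIO commutes with $C(X)$ modulo compact operators. It therefore has a class in $K_0(X)$, and a class in $K_1(X)$ if it is self-adjoint~\cite{HR2}. A homotopy $T_s$ is $*$-strongly continuous, and the commutators $[T_s,f]$ are norm-continuous compact families. It is also invertible modulo such families (see the proof of Lemma~\ref{ellk}). Hence it is a homotopy in Kasparov's sense, and we obtain additive maps
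\[
\varphi:\Ell_*(X)\longrightarrow K_*(X).
\]

\paragraph{Bounded classes.}
Since $K^*(X)\otimes\RR\simeq\check H^*(X;\RR)$, the index pairing assigns to $a\in K_*(X)$ functionals $\ch_qa$ on the \v Cech groups $\check H^q(X;\RR)$. These groups vanish for $q\ge N-1$, because $\RR^N\setminus X$ is connected. For $q\le N-2$, Alexander duality gives
\[
\operatorname{Hom}(\check H^q(X;\RR),\RR)\simeq H^{N-q}(\RR^N,\RR^N\setminus X;\RR)\simeq H^{N-q-1}(\RR^N\setminus X;\RR).
\]

\begin{definition}
An element of this group is \emph{bounded} if it is represented by a smooth closed form $\beta$ on $\RR^N\setminus X$ such that
\begin{equation}\label{growth}
|\beta(x)|\le C\dist(x,X)^{-\deg\beta}\qquad\text{for }\dist(x,X)\le2 .
\end{equation}
We denote by $K^b_*(X)$ the subgroup of those $a\in K_*(X)$ for which every $\ch_qa$ is bounded.
\end{definition}

\paragraph{The classification theorem.}

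\begin{theorem}\label{thmain}
For every admissible space $X$, the map $\varphi$ is injective and its image is $K_*^b(X)$.
\end{theorem}

It follows that $K^b_*(X)$ does not depend on the embedding and that $\Ell_*(X)$ does not depend on the measure. It also follows that every torsion class in $K_*(X)$ comes from an elliptic SIO.

\begin{corollary}\label{tame}
The map $\varphi:\Ell_*(X)\to K_*(X)$ is an isomorphism if the admissible space $X$ is bi-Lipschitz equivalent to one of the following\textup:
\begin{enumerate}
\item[\textup{(a)}] a compact subanalytic subset of a Euclidean space\textup;
\item[\textup{(b)}] a closed Lipschitz manifold\textup;
\item[\textup{(c)}] a compact connected stratified manifold with an edge-degenerate metric in the sense of~\textup{\cite{NSS}}.
\end{enumerate}
\end{corollary}

Case (a) includes polyhedra. It also includes complex projective varieties of pure positive dimension, with the ambient distance and the Fubini--Study volume.

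We prove the theorem in Sections~\ref{sk}--\ref{sc}. Section~\ref{sk} expresses $\Ell_*(X)$ through the algebras $Q(D)$. Section~\ref{ss} replaces these by algebras of functions, and Section~\ref{sc} compares the result with $K$-homology. The corollary is proved in Section~\ref{appl}.

\section{$\Ell$-groups and $K$-theory of band matrices}\label{sk}

Let $\ev_0,\ev_1:Q(I)\to Q(\CC)$ be the evaluation maps, and put
\[
J_i=(\ev_{0*}-\ev_{1*})K_i(Q(I))\subset K_i(Q(\CC)).
\]
An elliptic operator gives an invertible matrix over $Q(\CC)$. In the self-adjoint case we take the positive spectral projection of this matrix.

\begin{lemma}\label{ellk}
These constructions give isomorphisms
\[
\Ell_0(X)\simeq K_1(Q(\CC))/J_1,\qquad \Ell_1(X)\simeq K_0(Q(\CC))/(J_0+\ZZ[1]).
\]
\end{lemma}

\begin{proof}
We first check that a regular family $T$ is a homotopy if and only if it is invertible over $Q(I)$. The estimates \eqref{apriori} give $2C^2T^*T+2S^*S\ge1$ and the same inequality for $TT^*$, and this implies invertibility. Conversely, suppose that $T'_sT_s=1+S_s$, with $T'_s$ bounded and $S_s$ compact and norm continuous. Choose a finite-rank projection $p$ with $\|S_s(1-p)\|\le1/2$ for all $s$. Then $\|u\|\le C\|T_su\|+C\|pu\|$. The adjoint is treated in the same way.

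Thus the maps are well defined. They are onto, because band matrices are dense and invertibility is an open condition.

Now let $[T]-[T']=[F_0]-[F_1]$, with $F$ invertible over $Q(I)$. The family $T\oplus F_s\oplus F_0^{-1}$ has class $[T]$ at $s=0$ and class $[T']$ at $s=1$. Stabilize it and prolong it at both ends by norm-continuous paths of invertible matrices over $Q(\CC)$. We get an invertible matrix over $Q(I)$ with end values $T\oplus1$ and $T'\oplus1$. Lift it to $A(I)$ and approximate the lift by a band matrix $F'$. This is a homotopy by Proposition~\ref{matrices}. If the approximation is close enough, the linear paths from $T\oplus1$ to $F'_0$ and from $F'_1$ to $T'\oplus1$ are homotopies as well. This proves injectivity in the even case.

In the odd case, let $p,p'$ be the projections of the two operators, and let $[p]-[p']\in[P_0]-[P_1]+\ZZ[1]$ for a projection $P$ over $Q(I)$. Apply the same argument to $p\oplus P_s\oplus(1-P_0)$, stabilizing by the projections $0$ and $1$ and using self-adjoint lifts of the associated involutions.
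\end{proof}

\section{Finite-dimensional symbols}\label{ss}

\paragraph{Algebras of functions.}
Let $B(D)$ be the uniform closure of the bounded uniformly continuous functions $H\to D$ supported within a finite hyperbolic distance of $\cC$. Let $B_-(D)$ be the algebra of their restrictions to $H_-=\RR^N\times(0,1]$.

\begin{proposition}\label{thom}
There are isomorphisms
\[
\sigma:K_{*+1}(Q(D))\longrightarrow K_{*+N}(B_-(D)),
\]
natural with respect to the evaluations $I\to\CC$ and a rank-one embedding $\CC\to\cK$.
\end{proposition}

\begin{proof}
The product $(x,t)(x',t')=(x+tx',tt')$ makes $H$ a simply connected solvable Lie group, and the hyperbolic metric is left invariant. A right translation moves all points by the same distance, so right translations act continuously on $B(D)$. Since $H$ is amenable, $B(D)\rtimes H$ acts faithfully on $L^2(H)\otimes D$. It is the closure of the integral operators whose kernels are bounded, uniformly continuous, $D$-valued, and supported within a finite distance of the diagonal and of $\cC\times\cC$.

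Take $c\in C_c(H)$ of norm one, with support so small that the left translates $c_\la$, $\la\in\Lambda$, have disjoint supports. They define an isometry $v:\ell^2(\Lambda)\to L^2(H)$. If $a$ is a band matrix, then $vav^*$ is an integral operator of the above kind. If $k$ is such an integral operator, then $v^*kv$ is a band matrix. Thus $A(D)$ is a corner of $B(D)\rtimes H$.

This corner is full. Indeed, $\Lambda$ is at finite Hausdorff distance from $\cC$. So a uniform partition of unity of small mesh approximates any of our kernels by a finite sum of operators $\sum_\la|u_\la\rangle d_\la\langle u'_\la|$. Here the $d_\la\in D$ are bounded, and the functions $u_\la,u'_\la$ are uniformly bounded, equicontinuous, and supported within a fixed distance of $\la$. Each such operator is obtained from $\sum_\la|c_\la\rangle d_\la\langle c_\la|$ by left and right multiplication by multipliers.

Put $b(D)=B(D)/C_0(H,D)$. We have $C_0(H,D)\rtimes H=\cK(L^2H)\otimes D$, so $Q(D)$ is a full corner of $b(D)\rtimes H$. Applying Connes' Thom isomorphism \cite{Co,FS} $N+1$ times gives
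\[
K_{*+1}(Q(D))\simeq K_{*+1}(b(D)\rtimes H)\simeq K_{*+N}(b(D)).
\]
Finally, $b(D)=B_-(D)/C_0(H_-,D)$, and the ideal $C_0(H_-,D)$ is contractible. Every step is natural in $D$.
\end{proof}

\paragraph{Symbols as maps.}
Tile $H_-$ by the boxes $\square\times[2^{-j-1},2^{-j}]$, $j\ge0$, where $\square$ runs over the dyadic cubes of side $2^{-j}$. Their faces, subdivided at the bottom of each box by the next layer, make $H_-$ a cell complex. Up to isometries of $H$, it has finitely many types of cells. Put
\[
O_R=\{(x,t)\in H_-:\dist(x,X)>Rt\},
\]
and let $P_R$ be the union of the closed cells contained in $O_R$. Each $P_R$ contains $O_{R'}$ for large $R'$. The algebra $B_-(D)$ is the closure of the union of the ideals $B_R(D)$ of bounded uniformly continuous functions vanishing on $P_R$.

Let $Y$ be the unitary group $U(k)$ if $i$ is odd and the Grassmannian $\operatorname{Gr}_k(\CC^{2k})$ if $i$ is even, with base point $o$. Every element of $K_i(B_-(\CC))$ is represented by a uniformly continuous map
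\begin{equation}\label{symbol}
f:(H_-,P_R)\longrightarrow(Y,o)
\end{equation}
for some $R$ and $k$. After mollifying and increasing $R$, we may assume that $f$ is smooth with bounded differential. If $f$ represents $\sigma[T]$, we call it a \emph{symbol} of $T$. A continuous homotopy $G_s$ of maps \eqref{symbol} whose Lipschitz constants are bounded in $s$ defines an element of $K_i(B_-(I))$. Note that no bound on the speed of the homotopy is required.

\section{Comparison with Alexander duality}\label{sc}

The rest of the proof has four steps.
\begin{itemize}
\item With coefficients in $\cK$, Proposition~\ref{thom} identifies $K_*(X)$ with the $K$-theory of the pair $(\RR^N,\RR^N\setminus X)$.
\item On Chern characters this identification is Alexander duality, and \eqref{growth} becomes boundedness in the hyperbolic metric.
\item A continuous map \eqref{symbol} with bounded Chern character can be made Lipschitz, and a similar statement holds for homotopies.
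\item These facts determine the kernel and the image of $\varphi$.
\end{itemize}

\paragraph{1. Coefficients in $\cK$.}
For pairs of spaces, $K^*$ denotes representable $K$-theory.

\begin{lemma}\label{stable}
Forgetting uniform continuity gives isomorphisms
\[
K_*(B_-(\cK))\simeq\varinjlim_RK^*(H_-,P_R)\simeq K^*(\RR^N,\RR^N\setminus X).
\]
\end{lemma}

\begin{proof}
We use a standard comparison (cf.~\cite{EM}). Map $B_R(\cK)$ to the $\sigma$-$C^*$-algebra of all continuous $\cK$-valued functions vanishing on $P_R$, whose $K$-theory is $K^*(H_-,P_R)$~\cite{Ph}. Filter both algebras by skeleta. The subquotients are finite sums of algebras $C_0(\RR^m)\otimes\ell^\infty(S,\cK)$ and $\prod_SC_0(\RR^m,\cK)$, respectively, where $S$ is a set of cells of one type. Since $K_*(\ell^\infty(S,\cK))=\prod_SK_*(\cK)$, the five lemma gives the first isomorphism.

For the second, replace the system $P_R$ by the cofinal system $O_R$. The projection $O_R\to\RR^N\setminus X$ has a section, and its fibers are intervals. So it is a homotopy equivalence.
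\end{proof}

The second isomorphism holds in real cohomology for the same reason.

Let $\mathfrak D$ be the algebra of operators on $\ell^2(\Lambda)\otimes\ell^2$ that commute with all $f_\Lambda\otimes1$ modulo compact operators. Paschke duality~\cite{HR2} identifies $K_{*+1}(\mathfrak D/\cK)$ with $K_*(X)$, and $K_{*+1}(\mathfrak D)$ with the reduced group $\widetilde K_*(X)$. The subalgebra $A(\cK)\subset\mathfrak D$ is the Roe algebra of $\Lambda$.

We now use the theorem of Higson and Roe \cite[Sec.~8 and Appendix]{HR1}: for a proper geodesic Gromov hyperbolic space $Z$, the natural map $K_{*+1}(C^*Z)\to\widetilde K_*(\partial Z)$ from the $K$-theory of the Roe algebra is an isomorphism. Take for $Z$ the closed convex hull of $\cC$ in $H$. It is at finite Hausdorff distance from $\Lambda$, and its boundary is $X$. So the inclusion $A(\cK)\subset\mathfrak D$ is an isomorphism in $K$-theory. By the five lemma, $K_{*+1}(Q(\cK))\simeq K_*(X)$.

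Combining this with Proposition~\ref{thom} and Lemma~\ref{stable}, we get an isomorphism $\Theta$ and a commutative diagram
\begin{equation}\label{square}
\begin{CD}
K_{*+1}(Q(\CC))@>\sigma>\simeq>K_{*+N}(B_-(\CC))\\
@VVV @VVV\\
K_*(X)@<\Theta<\simeq<K^{*+N}(\RR^N,\RR^N\setminus X).
\end{CD}
\end{equation}
The left arrow induces $\varphi$, by Proposition~\ref{matrices}(3). The right arrow takes a map \eqref{symbol} to its ordinary homotopy class.

\paragraph{2. The Chern character.}

\begin{lemma}\label{chern}
Up to sign, the components of $\ch\Theta(\alpha)$ are Alexander dual to those of $\ch\alpha$.
\end{lemma}

\begin{proof}
Extend $f\in C(X)$ continuously to $\RR^N$ and regard it as independent of $t$. It defines a central $H$-invariant multiplier of $b(\cK)$, which does not depend on the extension and acts on the corner $Q(\cK)$ as $f_\Lambda$. The Thom isomorphism commutes with products and boundary maps~\cite{FS}. Hence
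\[
\Theta(\alpha\cdot e)=\pm\,\Theta(\alpha)\cap e,\qquad e\in K^*(X).
\]
The index $K_0(X)\to\ZZ$ is the boundary map of the extension $\cK\to A(\cK)\to Q(\cK)$. It therefore corresponds to the boundary map $K_N(b(\cK))\to K_{N+1}(C_0(H,\cK))=\ZZ$. Up to sign, the latter is restriction to a horizontal slice followed by the Bott isomorphism. Thus
\begin{equation}\label{pairing}
\langle\Theta(\alpha),e\rangle=\pm\int_{\RR^N\times\{\tau\}}\ch\alpha\wedge\ch e .
\end{equation}
Here $e$ is extended to a neighborhood $W$ of $X$, and $\tau$ is so small that the restriction of $\alpha$ to the slice is supported in $W$. The right-hand side is the pairing that defines Alexander duality.
\end{proof}

\begin{lemma}\label{forms}
A class in $H^m(\RR^N,\RR^N\setminus X;\RR)$, $m\ge2$, is bounded if and only if it is represented by a closed form $\omega$ on $H_-$ that vanishes on some $O_R$ and is bounded in the hyperbolic metric.
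\end{lemma}

\begin{proof}
Let $\beta$ be a closed $(m-1)$-form satisfying \eqref{growth}. Choose a smooth function $\chi$ on $H_-$, equal to $0$ outside $O_1$ and to $1$ on $O_2$, with Euclidean gradient $O(1/t)$. The form $d\chi\wedge\beta$ represents the relative class up to sign. Its Euclidean norm is $O(t^{-m})$, so its hyperbolic norm is bounded.

Conversely, given $\omega$, let $\gamma$ be a primitive on $\RR^N$ of the restriction of $\omega$ to $t=1$. Then
\[
\gamma-\int_t^1(i_{\partial/\partial t}\,\omega)(x,t')\,dt'
\]
is a primitive of $\omega$ on $H_-$. On $O_R$ it is closed and independent of $t$. So it defines a closed form $\beta$ on $\RR^N\setminus X$ that represents our class. Writing $r=\dist(x,X)$, we have for $r\le2$
\[
|\beta(x)|\le|\gamma(x)|+C\int_{r/R}^{\infty}t^{-m}\,dt\le C'r^{1-m}.\qedhere
\]
\end{proof}

\paragraph{3. Lipschitz maps.}
Take $k>N+3$. By Bott periodicity, each group $\pi_m(Y)$ with $m\le N+3$ is $\ZZ$ or $0$. In the first case let $\omega_m$ be the Chern character form of degree $m$ on $Y$; integration of $\omega_m$ is an isomorphism $\pi_m(Y)\to\ZZ$. In the second case put $\omega_m=0$.

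\begin{theorem}\label{lip}
Let $P\subset H_-$ be a subcomplex, and let $f:(H_-,P)\to(Y,o)$ be continuous.

\textup{(1)} If every class $f^*[\omega_m]\in H^m(H_-,P;\RR)$ is represented by a bounded cellular cocycle, then $f$ is homotopic relative to $P$ to a Lipschitz map.

\textup{(2)} If $f$ is Lipschitz and null-homotopic relative to $P$, then it has a null-homotopy $G_s$ relative to $P$ such that the Lipschitz constants of the maps $G_s$ are bounded in $s$.
\end{theorem}

We postpone the proof to the supplement.

\paragraph{4. End of the proof of Theorem~\ref{thmain}.}
\emph{Injectivity.} Let $\varphi[T]=0$, and let $f$ be a symbol of $T$. By \eqref{square}, $f$ is null-homotopic relative to $P_R$ once $R$ and $k$ are large. Theorem~\ref{lip}(2) gives an element of $K_{*+N}(B_-(I))$ with end values $\sigma[T]$ and $0$. By the naturality in Proposition~\ref{thom}, the class of $T$ lies in $J_{*+1}$. So it vanishes in $\Ell_*(X)$ by Lemma~\ref{ellk}.

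\emph{The image lies in $K^b_*(X)$.} If $f$ is a symbol of $T$, the forms $f^*\omega_m$ are bounded and vanish on some $O_R$. Hence $\varphi[T]\in K^b_*(X)$ by Lemmas~\ref{chern} and~\ref{forms}.

\emph{Every class in $K^b_*(X)$ occurs.} Let $a\in K^b_*(X)$, and represent $\Theta^{-1}(a)$ by a continuous map \eqref{symbol}. Increase $R$ if necessary. Then, by Lemmas~\ref{chern} and~\ref{forms}, the classes $f^*[\omega_m]$ with $m\ge2$ are represented by bounded forms vanishing on $P_R$. The class $f^*[\omega_1]$ vanishes, because $\RR^N\setminus X$ is connected. Integration over cells gives bounded cocycles. By Theorem~\ref{lip}(1) we may take $f$ Lipschitz, so that it defines an element of $K_{*+N}(B_-(\CC))$. By \eqref{square} and Lemma~\ref{ellk}, $a$ lies in the image of $\varphi$. \qed

\section{Applications}\label{appl}

\textbf{Spaces on which every class comes from an operator.}
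Corollary~\ref{tame} rests on the following criterion.

\begin{lemma}\label{density}
Let $z$ be a closed $q$-dimensional current supported in $X$, with $q\le N-2$. If its mass measure satisfies $\|z\|(B(x,\rho))\le C\rho^q$ for all balls, then its class is bounded.
\end{lemma}

\begin{proof}
Pull back the normalized volume form of $S^{N-1}$ by the map $(x,y)\mapsto(x-y)/|x-y|$, and integrate in $y$ against $z$. The result is the Gauss form $\beta$ on $\RR^N\setminus X$. It is closed, has degree $N-q-1$, and its periods are the linking numbers with $z$. Summation over dyadic annuli gives
\[
|\beta(x)|\le C\int|x-y|^{1-N}\,d\|z\|(y)\le C'\dist(x,X)^{q+1-N}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{tame}]
In each case we use a bi-Lipschitz embedding in $\RR^N$ and represent every real homology class by a current as in Lemma~\ref{density}. It suffices to consider $\rho\le1$.

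(a) Use the simplicial cycles of a subanalytic triangulation. A compact $q$-dimensional subanalytic set meets almost every affine plane of codimension $q$ in a uniformly bounded number of points~\cite{Ha}. The Cauchy--Crofton formula then gives the mass estimate.

(b) A closed Lipschitz $n$-manifold has a bi-Lipschitz embedding in a Euclidean space~\cite{LV}. If it is oriented, Poincar\'e duality represents every class by a current $[X]\llcorner\phi$, where $\phi$ is a closed smooth form defined near $X$. Its mass in a ball is at most $C\rho^n\le C\rho^q$. In the nonorientable case, push such currents forward from the orientation cover.

(c) Locally $X$ is the product of an open set in $\RR^l$ and the cone over a stratified manifold $\Omega$, with metric $dv^2+dr^2+r^2d\omega^2$. By induction $\Omega$ embeds in a sphere, and we embed the local model by $(v,r\omega)$. A partition of unity gives a bi-Lipschitz embedding of $X$ for which the blow-ups $\pi_j:M_j\to X\subset\RR^N$ of the closed strata are smooth maps.

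Consider the currents $\sum_j\pi_{j*}([M_j]\llcorner\phi_j)$, where $\phi_j$ is a smooth form on $M_j$ with values in the orientation bundle. They form a complex, because the boundary hypersurfaces of $M_j$ are fibered over the manifolds $M_i$ with $i<j$. When this complex is filtered by $j$, the quotients are de Rham complexes computing $H_*(M_j,\partial M_j;\RR)$. Hence it computes $H_*(X;\RR)$. It remains to check that for every blow-up $\pi$ and every $q$,
\[
\int_{\pi^{-1}B(x,\rho)}\|\Lambda^qd\pi\|\le C\rho^q .
\]
In the local model, $\|\Lambda^qd\pi\|\le C\sum_br^b\|\Lambda^bd\pi_\Omega\|$, where $b\ge q-l-1$. On the preimage of the ball, $(v,r)$ ranges over a set of volume $O(\rho^{l+1})$, and $\omega$ over a ball of radius $O(\min(1,\rho/r))$. By induction, the term with index $b$ contributes $O(\rho^{l+1+b})$, which is $O(\rho^q)$.
\end{proof}

On these spaces it follows that two elliptic SIO have stably homotopic nonzero multiples if and only if their indices with coefficients in every vector bundle agree.

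\medskip
\noindent\textbf{A curve with no Hilbert transform.}
On the round circle, $\Ell_1\simeq K_1\simeq\ZZ$ is generated by the Hilbert transform. The next example shows that the group $\Ell_*(X)$ is not a topological invariant.

\begin{proposition}
There is a Jordan curve $X\subset\RR^3$ with $\Ell_1(X)=0$.
\end{proposition}

\begin{proof}
Inside a ball, fix a solid torus $W$ and a circle $c$ that is disjoint from $W$ and links its core once. Fix also two disjoint arcs that join $W$ to the boundary of the ball and miss a disk spanning $c$. Take disjoint similar copies $(B_i,W_i,c_i)$ of this configuration, shrinking to a point. Let $X$ be a Jordan curve whose intersection with $B_i$ consists of the two arcs and an arc winding $i$ times around $W_i$. Equip $X$ with any doubling measure.

The length of $c_i$ is at most $C\dist(c_i,X)$. So the periods over $c_i$ of a $1$-form satisfying \eqref{growth} are bounded. But the linking number of $c_i$ with $X$ is $\pm i$. Hence no nonzero multiple of the fundamental class is bounded, and $K_1^b(X)=0$.
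\end{proof}

\noindent\textbf{An index formula.}
Taking $e=1$ in \eqref{pairing}, we obtain a formula valid on every admissible space. If $f$ is a symbol of an elliptic operator $T$, then
\[
\ind T=\pm\int_{\RR^N\times\{1\}}f^*\omega_N,
\]
with a sign depending only on $N$.

\section{Supplement. Proof of Theorem~\ref{lip}}

For finite complexes, statements of this kind are proved in \cite{FW,CDMW,Ma}. Here the complex is infinite and the primitives that occur are unbounded. We therefore let the speed of the homotopy depend on the cell.

Translations and dilations identify each cell with one of finitely many Euclidean boxes, with uniform bi-Lipschitz constants. We measure Lipschitz constants in these boxes. Each cell has a bounded number of faces. All constructions below are relative to $P$. After changing a map on a skeleton, we extend the change by the homotopy extension property. By approximation, we keep all maps Lipschitz on each individual cell, so that integrals and Stokes' formula make sense.

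\begin{lemma}\label{fill}
Let $\Delta$ be a box of dimension $m$, where $1\le m\le N+2$. For every $L$ there is an $L'$ with the following property. If $g:\Delta\to Y$ is Lipschitz, $g|_{\partial\Delta}$ is $L$-Lipschitz, and $|\int_\Delta g^*\omega_m|\le L$, then $g$ is homotopic relative to $\partial\Delta$ to an $L'$-Lipschitz map.
\end{lemma}

\begin{proof}
By the Arzel\`a--Ascoli theorem, there are finitely many $L$-Lipschitz maps $u_i:\partial\Delta\to Y$ such that any other is within half the injectivity radius of one of them. The geodesic homotopy from $g|_{\partial\Delta}$ to a suitable $u_i$ has Lipschitz constant bounded in terms of $L$. Deform $g$ so that it equals this homotopy on a collar of $\partial\Delta$, and a rescaled extension $g'$ of $u_i$ on the inner box. Then $\int g'^*\omega_m$ is bounded in terms of $L$.

The homotopy classes of extensions of $u_i$ form a torsor over $\pi_m(Y)$. By the choice of $\omega_m$, only finitely many of them satisfy this bound. Choose a Lipschitz representative of each.
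\end{proof}

For a map $g$, let $z_m(g)$ be the cellular cocycle $\tau\mapsto\int_\tau g^*\omega_m$. For a homotopy $G$ and an $m$-cell $\tau$, put
\[
h_m(\tau,s)=\int_{\tau\times[0,s]}G^*\omega_{m+1}.
\]
With suitable orientations, Stokes' formula reads
\begin{equation}\label{stokes}
z_{m+1}(G_s)=z_{m+1}(G_0)+dh_m(\cdot,s).
\end{equation}

\paragraph{Proof of (1).}
Suppose that $f$ is uniformly Lipschitz on the cells of dimension less than $m$ and that $z_m(f)$ is bounded. For $m=0$ this is no restriction. By hypothesis, $z_{m+1}(f)=z'+db$, where $z'$ is bounded and $b$ is a real cochain vanishing on $P$. If $\omega_{m+1}=0$, take $b=0$.

By Lemma~\ref{fill}, homotopies relative to the boundaries make $f$ uniformly Lipschitz on the $m$-cells. The homotopy on a cell $\tau$ can be altered by any element of $\pi_{m+1}(Y)$. So we can arrange that $|h_m(\tau,1)+b(\tau)|\le1$. By \eqref{stokes}, the new map has the bounded cocycle $z'+d(b+h_m(\cdot,1))$ in degree $m+1$. This completes the inductive step, and the induction ends at $m=N+1$.

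\paragraph{Proof of (2).}
Let $G$ be a homotopy with $G_0=f$ and $G_1=o$. We deform it, keeping the ends fixed, so that for some $L$ every cell $\tau$ has the following two properties.
\begin{enumerate}
\item[(i)] For some integer $n(\tau)\ge1$, the map $G$ is $L$-Lipschitz on $\tau\times[0,1]$ when the interval is given length $n(\tau)$.
\item[(ii)] $|h_m(\tau,s)-s\,h_m(\tau,1)|\le L$ for all $s$, where $m=\dim\tau$.
\end{enumerate}
Property (i) for all cells implies the assertion.

Assume both properties for the cells of dimension less than $m$. Setting $s=1$ in \eqref{stokes} gives $dh_{m-1}(\cdot,1)=-z_m(f)$. Hence, by (ii),
\[
z_m(G_s)=z_m(f)+s\,dh_{m-1}(\cdot,1)+O(1)=(1-s)z_m(f)+O(1).
\]
Since $f$ is Lipschitz, $z_m(G_s)$ is bounded uniformly in $s$. For $m=0$ this is trivial.

Let $\tau$ be an $m$-cell. Choose $n=n(\tau)$ at least as large as $|h_m(\tau,1)|$ and as the integers already assigned to the faces of $\tau$, and put $s_a=a/n$. We deform $G$ on $\tau\times[0,1]$ relative to its boundary in three steps. These deformations do not change $h_m(\tau,1)$.

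First, use Lemma~\ref{fill} to make $G$ uniformly Lipschitz on the slices $\tau\times\{s_a\}$, $0<a<n$.

Second, alter $G$ on the two slabs adjacent to the slice $\tau\times\{s_a\}$ by opposite elements of $\pi_{m+1}(Y)$. This preserves the homotopy class on $\tau\times[0,1]$ relative to the boundary. If $\omega_{m+1}\ne0$, it changes $h_m(\tau,s_a)$ by an arbitrary integer, and otherwise $h_m=0$. So we can achieve
\begin{equation}\label{round}
|h_m(\tau,s_a)-s_ah_m(\tau,1)|\le1\qquad\text{for all }a.
\end{equation}

Third, rescale each slab $\tau\times[s_a,s_{a+1}]$ to unit length in time. By the first step and the choice of $n$, the map $G$ is uniformly Lipschitz on the boundary of the slab. By \eqref{round}, the integral of $G^*\omega_{m+1}$ over the slab is at most $3$ in absolute value. Lemma~\ref{fill} now makes $G$ uniformly Lipschitz on every slab.

This gives (i) for $\tau$, with a constant independent of $\tau$. The function $h_m(\tau,s)$ then varies by a bounded amount on each slab, so (ii) follows from \eqref{round}. The induction again ends at $m=N+1$, and Theorem~\ref{lip} is proved. \qed

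\begin{thebibliography}{99}
\small

\bibitem{As} P.~Assouad, Plongements lipschitziens dans $\RR^n$, \emph{Bull. Soc. Math. France} \textbf{111} (1983), 429--448.

\bibitem{At} M.~F.~Atiyah, Global theory of elliptic operators, in \emph{Proc. Int. Conf. on Functional Analysis and Related Topics (Tokyo, 1969)}, Univ. of Tokyo Press, 1970, 21--30.

\bibitem{AH} P.~Auscher and T.~Hyt\"onen, Orthonormal bases of regular wavelets in spaces of homogeneous type, \emph{Appl. Comput. Harmon. Anal.} \textbf{34} (2013), 266--296.

\bibitem{BL} K.~Bohlen and J.-M.~Lescure, A geometric approach to $K$-homology for Lie manifolds, arXiv:1904.04069.

\bibitem{BDF} L.~Brown, R.~Douglas, and P.~Fillmore, Extensions of $C^*$-algebras and $K$-homology, \emph{Ann. of Math.} \textbf{105} (1977), 265--324.

\bibitem{CDMW} G.~Chambers, D.~Dotterrer, F.~Manin, and S.~Weinberger, Quantitative null-cobordism, \emph{J. Amer. Math. Soc.} \textbf{31} (2018), 1165--1203.

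\bibitem{CW} R.~Coifman and G.~Weiss, \emph{Analyse harmonique non-commutative sur certains espaces homog\`enes}, Lecture Notes in Math. 242, Springer, 1971.

\bibitem{Co} A.~Connes, An analogue of the Thom isomorphism for crossed products of a $C^*$-algebra by an action of $\RR$, \emph{Adv. Math.} \textbf{39} (1981), 31--55.

\bibitem{CST} A.~Connes, D.~Sullivan, and N.~Teleman, Quasiconformal mappings, operators on Hilbert space, and local formulae for characteristic classes, \emph{Topology} \textbf{33} (1994), 663--681.

\bibitem{DL} C.~Debord and J.-M.~Lescure, $K$-duality for stratified pseudomanifolds, \emph{Geom. Topol.} \textbf{13} (2009), 49--86.

\bibitem{DLR} C.~Debord, J.-M.~Lescure, and F.~Rochon, Pseudodifferential operators on manifolds with fibred corners, \emph{Ann. Inst. Fourier} \textbf{65} (2015), 1799--1880.

\bibitem{DS} C.~Debord and G.~Skandalis, Adiabatic groupoid, crossed product by $\RR_+^*$ and pseudodifferential calculus, \emph{Adv. Math.} \textbf{257} (2014), 66--91.

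\bibitem{EM} H.~Emerson and R.~Meyer, Dualizing the coarse assembly map, \emph{J. Inst. Math. Jussieu} \textbf{5} (2006), 161--186.

\bibitem{En} A.~Engel, Uniform $K$-theory, and Poincar\'e duality for uniform $K$-homology, \emph{J. Funct. Anal.} \textbf{276} (2019), 2103--2155.

\bibitem{FS} T.~Fack and G.~Skandalis, Connes' analogue of the Thom isomorphism for the Kasparov groups, \emph{Invent. Math.} \textbf{64} (1981), 7--14.

\bibitem{FW} S.~Ferry and S.~Weinberger, Quantitative algebraic topology and Lipschitz homotopy, \emph{Proc. Natl. Acad. Sci. USA} \textbf{110} (2013), 19246--19250.

\bibitem{GL} D.~Grieser and M.~Lesch, On the $L^2$-Stokes theorem and Hodge theory for singular algebraic varieties, \emph{Math. Nachr.} \textbf{246/247} (2002), 68--82.

\bibitem{Ha} R.~Hardt, Some analytic bounds for subanalytic sets, in \emph{Differential Geometric Control Theory}, Progr. Math. 27, Birkh\"auser, 1983, 259--267.

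\bibitem{HR1} N.~Higson and J.~Roe, On the coarse Baum--Connes conjecture, in \emph{Novikov Conjectures, Index Theorems and Rigidity}, Vol.~2, London Math. Soc. Lecture Note Ser. 227, 1995, 227--254.

\bibitem{HR2} N.~Higson and J.~Roe, \emph{Analytic $K$-Homology}, Oxford Univ. Press, 2000.

\bibitem{Hi} M.~Hilsum, Signature operator on Lipschitz manifolds and unbounded Kasparov bimodules, in Lecture Notes in Math. 1132, Springer, 1985, 254--288.

\bibitem{Ho} L.~H\"ormander, \emph{The Analysis of Linear Partial Differential Operators III}, Springer, 1985.

\bibitem{Ka} G.~G.~Kasparov, Topological invariants of elliptic operators. I: $K$-homology, \emph{Math. USSR-Izv.} \textbf{9} (1975), 751--792.

\bibitem{LV} J.~Luukkainen and J.~V\"ais\"al\"a, Elements of Lipschitz topology, \emph{Ann. Acad. Sci. Fenn. Ser. A I Math.} \textbf{3} (1977), 85--122.

\bibitem{Ma} F.~Manin, Plato's cave and differential forms, \emph{Geom. Topol.} \textbf{23} (2019), 3141--3202.

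\bibitem{MC} Y.~Meyer and R.~Coifman, \emph{Wavelets: Calder\'on--Zygmund and Multilinear Operators}, Cambridge Univ. Press, 1997.

\bibitem{NSS} V.~E.~Nazaikinskii, A.~Yu.~Savin, and B.~Yu.~Sternin, On the homotopy classification of elliptic operators on stratified manifolds, arXiv:math/0608332.

\bibitem{NSS2} V.~E.~Nazaikinskii, A.~Yu.~Savin, and B.~Yu.~Sternin, Elliptic theory on manifolds with corners. II. Homotopy classification and $K$-homology, arXiv:math/0608354.

\bibitem{Ph} N.~C.~Phillips, Representable $K$-theory for $\sigma$-$C^*$-algebras, \emph{$K$-Theory} \textbf{3} (1989), 441--478.

\bibitem{Sa} A.~Savin, Elliptic operators on manifolds with singularities and $K$-homology, \emph{$K$-Theory} \textbf{34} (2005), 71--98.

\bibitem{Si} I.~M.~Singer, Future extensions of index theory and elliptic operators, in \emph{Prospects in Mathematics}, Ann. of Math. Studies 70, 1971, 171--185.

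\bibitem{Sp} J.~\v Spakula, Uniform $K$-homology theory, \emph{J. Funct. Anal.} \textbf{257} (2009), 88--121.

\bibitem{SW} J.~\v Spakula and R.~Willett, A metric approach to limit operators, \emph{Trans. Amer. Math. Soc.} \textbf{369} (2017), 263--308.

\bibitem{Su} D.~Sullivan, Hyperbolic geometry and homeomorphisms, in \emph{Geometric Topology}, Academic Press, 1979, 543--555.

\bibitem{Te} N.~Teleman, The index of signature operators on Lipschitz manifolds, \emph{Publ. Math. IH\'ES} \textbf{58} (1983), 39--78.

\bibitem{VK} A.~L.~Vol'berg and S.~V.~Konyagin, On measures with the doubling condition, \emph{Math. USSR-Izv.} \textbf{30} (1988), 629--638.

\end{thebibliography}

\end{document}
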